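# Typical scales and Milnor's conjecture for quadratic volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an open manifold with $\mathrm{Ric}\ge0$. We prove that $\pi_1(M)$ is finitely generated if $M$ has at most quadratic volume growth. If the growth is $o(R^2)$, we prove that the theorems of Bochner and Cheeger–Gromoll for closed manifolds extend to $M$; in particular, $\pi_1(M)$ is virtually abelian. This answers questions of Navarro, Pan and Zhu. The main step shows that an asymptotic cone of rectifiable dimension $k$ forces volume growth of order at least $k$ along the corresponding scales. This proves a conjecture of Ye for that notion of dimension.

## 1. Introduction

Throughout, $(M^n,p)$ is a complete, connected, noncompact Riemannian manifold with $n\ge2$ and $\mathrm{Ric}\ge0$. We write $|G|$ for the volume of a set $G$, and put
$$V(x,r)=|B_r(x)|,\qquad V(R)=V(p,R),\qquad d_x=d(x,\cdot).$$

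An *asymptotic cone* is a pointed Gromov–Hausdorff limit $(X,o)$ of $(R_i^{-1}M,p)$ with $R_i\to\infty$. We write $\dim X$ for its rectifiable dimension. This is the unique $k$ such that the *$k$-regular* points, those whose tangent cones all equal $\mathbb R^k$, have full limit measure [CN]. These points are dense. The point $o$ is a *pole* if every point of $X$ lies on a ray from $o$.

**Theorem A.** *If $V(R)=O(R^2)$, then the base point of every asymptotic cone is a pole, and $\pi_1(M)$ is finitely generated.*

**Theorem B.** *Suppose $V(R)=o(R^2)$.*

1. *Either $M=\mathbb R\times N$ with $N$ compact, or $\operatorname{diam}\partial B_R(p)=o(R)$ in the distance of $M$.*
2. *Every class in $H^1(M;\mathbb R)$ is represented by a parallel $1$-form.*
3. *$\pi_1(M)$ has a finite-index subgroup $\mathbb Z^b$ with $0\le b\le n-1$. The universal cover splits isometrically as $\mathbb R^b\times N$, and $\mathbb Z^b$ acts on $\mathbb R^b$ as a lattice of translations.*
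4. *If $\mathrm{Ric}>0$ at one point, then $\pi_1(M)$ is finite.*

**Theorem C.** *Let $(R_i^{-1}M,p)\to(X,o)$ with $R_i\to\infty$, and let $k=\dim X$. Then*
$$\liminf_{i\to\infty}V(R_i)/R_i^k>0 .$$
*If $o$ is not a pole, then $V(R_i)/R_i^k\to\infty$.*

### Previous results

Milnor [Mi] conjectured that $\pi_1(M)$ is always finitely generated. This is true for $n=3$ (Liu [Liu]). It is false for $n\ge6$ (Bruè–Naber–Semola [BNS]), and Wu–Yan [WY] have given counterexamples for $n=4,5$.

To my knowledge, the only upper volume bound previously known to imply finite generation by itself is Sormani's linear bound $V(R)=O(R)$ [S1, S2], which also gives B(1). Under linear growth, Navarro–Pan–Zhu [NPZ1] proved virtual abelianness, and finiteness when $\mathrm{Ric}>0$. Huang–Huang [HH] proved the splitting of the universal cover in that case.

Question 1.4 of [NPZ1] asks whether finite generation, virtual abelianness and finiteness hold when $V(R)=o(R^{1+\delta})$ for some $\delta<1$. Two partial answers are known.

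- Ye [Ye] obtained finite generation under extra hypotheses on the volumes of unit balls or on the asymptotic cone.
- Navarro–Pan–Zhu [NPZ2] assumed sublinear diameter growth and a bound on $\mathrm{RV}(s)=\limsup_{r\to\infty}V(sr)/V(r)$. They proved virtual abelianness if $\mathrm{RV}(s)=o(s^2)$. They proved finiteness if $\mathrm{RV}(s)=o(s^{1+\delta})$ and $\mathrm{Ric}>0$ somewhere. Both bounds imply $V(R)=o(R^2)$.

Theorems A and B answer all three parts of that question affirmatively, with no extra hypotheses. They also show that the counterexample sought in [NPZ2, Question 1.1] does not exist, and they answer [NPZ2, Question 1.3] on diameter growth.

Ye [Ye, §1] conjectured, assuming $\inf_xV(x,1)>0$, that $\liminf V(R)/R^k=0$ forces some asymptotic cone to have dimension less than $k$, and that $V(R)=o(R^k)$ forces this for every cone. He proved a result of the first kind when all asymptotic cones are metric cones. Theorem C proves both statements for rectifiable dimension, without the assumption on unit balls. In a related direction, Ren [Ren] recently proved that all regular points of a fixed Ricci limit space have the same dimension. That result is not used here.

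### Sharpness

No part of Theorem B holds as stated with $O(R^2)$ in place of $o(R^2)$. Part (1) fails for $\mathbb R^2$. The other parts fail for Nabonnand's metric on $\mathbb R^3\times S^1$, which has $\mathrm{Ric}>0$ and quadratic growth [NPZ1, Remark 1.5]. The exponent in Theorem C is attained by products of $\mathbb R^k$ with compact manifolds. I do not know whether the exponent in Theorem A is optimal.

### Method

Two steps of the proof parallel Jansen's theorem on typical scales [J], which builds on Kapovitch–Wilking [KW]. When manifolds collapse to a $k$-dimensional space, harmonic splitting maps make the $k$ directions persist at smaller scales around most points. At a suitable scale one then sees $\mathbb R^k\times K$ with $K$ compact and nontrivial. Section 2 gives a volume form of the first statement, and Section 5 proves an analogue of the second.

The base point $p$ need not be typical. We transfer information from typical points to $p$ through the inequality
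$$V(x,r)\,V(x,R)\le C(n)\exp\Big(\frac{2}{V(x,R)}\int_{B_R(x)}\log V\big(y,\sqrt{rR}\big)\,dy\Big),\qquad 0<r\le R,\tag{1}$$
which is proved in Section 3. Theorem B(2) also needs a nonlinear Bochner argument, given in Section 6.

## 2. Volume at typical points

Call $B_\sigma(q)$ *$(k,\delta)$-Euclidean* if $B_{\sigma/\delta}(q)$ is within pointed Gromov–Hausdorff distance $\delta\sigma$ of the ball of the same radius in $\mathbb R^k$. Here $1\le k\le n$.

The next lemma is a volume counterpart of [J, Lemma 2.9]. The integration by parts in its proof goes back to [CC2].

**Lemma 1.** *There are $\delta(n)>0$ and $\Lambda(n)$ with the following property. If $B_\sigma(q)$ is $(k,\delta(n))$-Euclidean and $0<s\le\sigma$, then the set*
$$G=\{y\in B_\sigma(q): V(y,s)\le \Lambda\,(s/\sigma)^k\,V(q,\sigma)\}$$
*has volume at least $V(q,\sigma)/2$.*

*Proof.* Rescale so that $\sigma=1$, and put $v=V(q,1)$. Constants $C$ depend only on $n$.

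We use the Cheeger–Colding splitting maps in the form of [J, Lemma 2.5]. Given $\eta>0$, if $\delta$ is small enough, there is a harmonic map $h:B_4(q)\to\mathbb R^k$ with $|\nabla h_a|\le C$ and
$$\int_{B_4(q)}\big(|Q-I|+|\operatorname{Hess}h|^2\big)\le\eta v,\qquad Q_{ab}=\langle\nabla h_a,\nabla h_b\rangle .$$
Fix $\eta(n)\le1$ so small that $\det Q\ge\frac12$ on $B_1(q)$ outside a set of volume at most $v/4$.

Let $\phi=\min\{1,(2-d_q)_+\}$, and let $\nu$ be the push-forward under $h$ of the measure $v^{-1}\phi\det Q\,d\mathrm{vol}$. For $\zeta\in C_c^\infty(\mathbb R^k)$, Cramer's rule gives
$$(\partial_a\zeta\circ h)\det Q=\sum_b(\operatorname{adj}Q)_{ba}\langle\nabla(\zeta\circ h),\nabla h_b\rangle .$$
Multiply by $\phi$ and integrate by parts. The gradient and Hessian bounds give
$$\Big|\int\partial_a\zeta\,d\nu\Big|\le C\|\zeta\|_\infty .$$
Apply the $L^1$ Sobolev inequality to mollifications of the compactly supported measure $\nu$. It shows that $\nu$ has a density of norm at most $C$ in $L^{k/(k-1)}$, or in $L^\infty$ if $k=1$. Hence
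$$\nu(T)\le C|T|^{1/k}\quad\text{for all Borel }T\subset\mathbb R^k .$$

Let $S=B_1(q)\setminus G$, and choose a maximal $2s$-separated subset of $S$. The $s$-balls about its points are disjoint, lie in $B_2(q)$, and have volume greater than $\Lambda s^kv$. So there are at most $2^n\Lambda^{-1}s^{-k}$ of them. The corresponding $2s$-balls cover $S$. Thus $h(S)$ lies in a union $T$ of Euclidean balls with $|T|\le C/\Lambda$, and
$$|S|\le \frac v4+2\int_S\det Q\le\frac v4+2v\,\nu(T)\le \frac v4+C\Lambda^{-1/k}v .$$
This is at most $v/2$ when $\Lambda$ is large. ∎

## 3. From typical points to every point

Let $P_t=e^{t\Delta}$, with kernel $H_t$. It is symmetric and satisfies $P_t1=1$. We use four known facts.

**(H1)** $P_t(d_x^2)\le d_x^2+2nt$, and $P_t$ does not increase Lipschitz constants. These follow from Laplacian comparison and the Bakry–Émery estimate.

**(H2)** The Li–Yau bounds [LY]:
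$$\frac{c(n)}{V(y,\sqrt t)}e^{-d(y,z)^2/3t}\le H_t(y,z)\le\frac{C(n)}{V(y,\sqrt t)} .$$

**(H3)** Wang's log-Harnack inequality [W]:
$$\int H_t(y,z)\log\frac{H_t(y,z)}{H_t(x,z)}\,dz\le\frac{d(x,y)^2}{4t}.$$

**(H4)** The integrated maximum principle [Gri, Theorem 12.1]: if $f\in L^2$, $\rho$ is $1$-Lipschitz and $a\ge0$, then
$$t\mapsto\int(P_tf)^2\exp\frac{\rho^2}{2(t+a)}$$
is nonincreasing on $(0,\infty)$, and on $[0,\infty)$ if $a>0$.

The Gaussian exponents in (H3) and (H4) will cancel exactly.

Fix $x\in M$ and $r>0$, and define
$$u_t=\frac{P_t\mathbf 1_{B_r(x)}}{V(x,r)},\qquad \rho=(d_x-r)_+,\qquad F_t=u_t^2e^{\rho^2/2t},\qquad E(t)=\int_MF_t .$$
By (H4), $E$ is nonincreasing. Since $\rho=0$ on $B_r(x)$, letting $a\downarrow0$ in (H4) gives
$$E(t)\le 1/V(x,r).\tag{2}$$

**Proposition 2.** *Let $R\ge r$ and $t=rR$. If $G\subset B_R(x)$ is measurable and $|G|\ge\theta V(x,R)$ with $\theta>0$, then*
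$$\int_GP_tF_t\ \ge\ c(n,\theta)\,V(x,R)\exp\Big(-\frac2{|G|}\int_G\log V(y,\sqrt t)\,dy\Big).$$

The left side is at most $E(t)$. So (2) and the choice $G=B_R(x)$ give (1).

*Proof.* By (H2), the logarithms below grow at most quadratically, so their heat averages converge. By (H1) and (H2),
$$\int H_t(y,z)\log H_t(y,z)\,dz\ge-\log V(y,\sqrt t)-C .$$

Let $y\in B_R(x)$ and $x'\in B_r(x)$. Then $d(x',y)^2\le d_x(y)^2+3t$, and (H3) gives
$$P_t\big(\log H_t(x',\cdot)\big)(y)\ge-\log V(y,\sqrt t)-\frac{d_x(y)^2}{4t}-C .$$
The function $u_t$ is the average of $H_t(x',\cdot)$ over $x'\in B_r(x)$. By concavity of the logarithm, the same lower bound holds for $P_t(\log u_t)(y)$.

Next, $\rho^2\ge d_x^2-2rd_x$, and $P_td_x(y)\le\sqrt{1+2n}\,R$ by (H1). Hence
$$P_t(\rho^2)(y)\ge P_t(d_x^2)(y)-Ct.$$
Combining these estimates gives
$$P_t(\log F_t)(y)\ge-2\log V(y,\sqrt t)-D(y)-C,\qquad D:=n+\frac{d_x^2-P_t(d_x^2)}{2t}.\tag{3}$$
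By (H1), $D\ge0$ on $M$.

To bound the mean of $D$, let $\phi=\min\{1,(2-d_x/R)_+\}$ and $f=\min\{d_x,2R\}^2$. Then $f\le d_x^2$, with equality on $\operatorname{supp}\phi$, and $f$ is $4R$-Lipschitz. Therefore
$$\int\phi\,\big(d_x^2-P_t(d_x^2)\big)\le\int\phi\,(f-P_tf)=\int_0^t\!\!\int\langle\nabla\phi,\nabla P_sf\rangle\,ds\le4t\,V(x,2R).$$
It follows that
$$\int_GD\le\int\phi D\le(n+2)2^n\theta^{-1}|G|.$$

Two applications of Jensen's inequality give
$$\frac1{|G|}\int_GP_tF_t\ge\exp\Big(\frac1{|G|}\int_GP_t(\log F_t)\Big).$$
Inserting (3) completes the proof. ∎

## 4. Proof of Theorem C

Use the notation of Section 3 with $x=p$ and $r=1$. Constants in this section are independent of $i$.

**Step 1: the lower bound.** Fix $w\in X$, points $w_i\in M$ converging to $w$, and $\varepsilon>0$. Put $L=d(o,w)+\varepsilon+1$ and $t_i=LR_i$. We claim that, for large $i$,
$$c\,\frac{R_i^k}{V(R_i)}\le\int_{B_{\varepsilon R_i}(w_i)}F_{t_i}+\frac{C}{R_i}.\tag{4}$$

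Choose a $k$-regular point $q\in B_{\varepsilon/4}(w)$ and points $q_i\to q$. Fix $\sigma\in(0,\varepsilon/8)$ so small that $B_{\sigma R_i}(q_i)$ is $(k,\delta(n))$-Euclidean for all large $i$. Eventually $\sqrt{t_i}\le\sigma R_i$. Lemma 1 and Bishop–Gromov then give $\theta>0$ and sets
$$G_i\subset B_{\varepsilon R_i/2}(w_i)\subset B_{LR_i}(p)$$
such that
$$|G_i|\ge\theta V(LR_i),\qquad V(y,\sqrt{t_i})\le CR_i^{-k/2}V(R_i)\quad\text{for }y\in G_i .$$
Proposition 2, with $R=LR_i$, yields
$$c\,\frac{R_i^k}{V(R_i)}\le\int_{G_i}P_{t_i}F_{t_i}=\int_MF_{t_i}\,P_{t_i}\mathbf 1_{G_i}.$$

We have $P_{t_i}\mathbf 1_{G_i}\le1$ everywhere. Outside $B_{\varepsilon R_i}(w_i)$, (H1) and Chebyshev's inequality give
$$P_{t_i}\mathbf 1_{G_i}\le \frac{2nt_i}{(\varepsilon R_i/2)^2}\le \frac C{R_i}.$$
Together with (2), this proves (4). The right side of (4) is bounded by (2), which proves the first assertion.

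**Step 2: the non-polar case.** Put $E_\infty=\lim_{t\to\infty}E(t)$. For $\ell>1$ define
$$\beta_\ell(z)=\begin{cases}\ell-d(z,M\setminus B_\ell(p)),&z\in B_\ell(p),\\ d_p(z),&z\notin B_\ell(p),\end{cases}\qquad\rho_\ell=(\beta_\ell-1)_+ .$$
The function $\rho_\ell$ is $1$-Lipschitz. It satisfies $0\le\rho_\ell\le\rho$, with $\rho_\ell=\rho$ outside $B_\ell(p)$.

By (H4), $E_\ell(t)=\int u_t^2e^{\rho_\ell^2/2t}$ is nonincreasing. Since $M$ has infinite volume, (H2) shows that $u_t\to0$ uniformly as $t\to\infty$. Thus $E(t)-E_\ell(t)\to0$ for each fixed $\ell$, and so $E_\ell(t)\ge E_\infty$ for all $t$. Equivalently,
$$\int_MF_t\big(1-e^{-(\rho^2-\rho_\ell^2)/2t}\big)\le E(t)-E_\infty\qquad\text{for all }t>0,\ \ell>1 .\tag{5}$$

Suppose $w\in X$ lies on no ray from $o$. Then $w\ne o$, and there is $a>d(o,w)$ with
$$d(o,w)+d\big(w,X\setminus B_a(o)\big)>a .$$
Indeed, otherwise $w$ lies on arbitrarily long segments from $o$, and these subconverge to a ray.

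Hence there is $\varepsilon>0$ such that, for large $i$, every $z\in B_{\varepsilon R_i}(w_i)$ satisfies
$$d_p(z)\ge\varepsilon R_i,\qquad \beta_{aR_i}(z)\le d_p(z)-\varepsilon R_i .$$
On this ball $\rho-\rho_{aR_i}\ge\varepsilon R_i-1$, so
$$\frac{\rho^2-\rho_{aR_i}^2}{2t_i}\ge\frac{(\varepsilon R_i-1)^2}{2LR_i}\to\infty .$$
For large $i$, (5) therefore gives
$$\int_{B_{\varepsilon R_i}(w_i)}F_{t_i}\le2\big(E(t_i)-E_\infty\big)\to0 .$$
By (4), $R_i^k/V(R_i)\to0$. ∎

## 5. Proofs of Theorems A and B(1)

An asymptotic cone of dimension one is isometric to a line or a half-line [KL]. We must exclude a half-line based at an interior point. To do so, we find a typical scale at $p$ itself. The argument is a critical rescaling in the style of [Pan]. A version without compactness of $K$ appears in [Ye, §3].

**Lemma 3.** *Suppose $(\mathbb R,0)$ is an asymptotic cone of $M$, and $M$ is not the product of a line and a compact manifold. Then some asymptotic cone is $\mathbb R\times K$, where $K$ is compact and is not a point.*

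*Proof.* For a pointed proper length space $(Y,y)$, let $f(Y)$ be the infimum of the distortions of correspondences between $\bar B_1(y)$ and $[-1,1]$ that contain $(y,0)$. This quantity is continuous under pointed Gromov–Hausdorff convergence. Put $\eta=1/100$.

*Claim.* Let $Y$ be $M$ or one of its asymptotic cones. If $f(\lambda^{-1}Y)\le\eta$ for all $\lambda\ge\lambda_0$, then $Y=\mathbb R\times K$ with $K$ compact.

For $\lambda\ge\lambda_0$, use a correspondence of distortion less than $2\eta$. Points of the sphere $\{d_y=\lambda\}$ correspond to points within $2\eta$ of $\pm1$. So any two points of this sphere are at distance at most $\lambda/10$ or at least $\lambda$. Among any three of them, two are within $\lambda/10$.

Take a ray $\gamma$ from $y$. Then $Y\setminus B_{\lambda_0}(y)$ is the disjoint union of the closed sets $Y_+$ and $Y_-$ defined respectively by
$$d\big(z,\gamma(d_y(z))\big)\le d_y(z)/10\qquad\text{and}\qquad d\big(z,\gamma(d_y(z))\big)\ge d_y(z).$$
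The set $Y_+$ is unbounded. So is $Y_-$: for large $\lambda$, the points corresponding to $\pm1$ are more than $(2-2\eta)\lambda$ apart, whereas they would be within $(\frac15+2\eta)\lambda$ if both lay in $Y_+$.

Every segment from $Y_+$ to $Y_-$ meets $B_{\lambda_0}(y)$, so $Y$ contains a line. By the splitting theorem [CC1], $Y=\mathbb R\times K$. If $K$ were noncompact, it would contain a ray from the base point. The sphere of radius $\lambda$ would then contain three points at mutual distance at least $\lambda$. This proves the claim.

Now let $(R_i^{-1}M,p)\to(\mathbb R,0)$. By the claim, $f(s^{-1}M)>\eta$ for arbitrarily large $s$. For large $i$, let $s_i$ be the largest $s\le R_i$ with $f(s^{-1}M)\ge\eta$. Then $s_i\to\infty$ and $f(s_i^{-1}M)=\eta$. Also $R_i/s_i\to\infty$, since otherwise a subsequence of $s_i^{-1}M$ would converge to $\mathbb R$.

A sublimit $Y$ of $(s_i^{-1}M,p)$ thus satisfies $f(Y)=\eta$ and $f(\lambda^{-1}Y)\le\eta$ for all $\lambda\ge1$. By the claim, $Y=\mathbb R\times K$ with $K$ compact. Since $f(Y)>0$, $K$ is not a point. ∎

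**The asymptotic cones.** Suppose $V(R)=O(R^2)$. If $M$ is the product of a line and a compact manifold, its only cone is $(\mathbb R,0)$. Assume it is not such a product.

By Theorem C, the base point of every cone of dimension at least two is a pole. A space $\mathbb R\times K$ as in Lemma 3 has no pole. It is neither a line nor a half-line, so it has dimension at least two. It therefore cannot occur, and Lemma 3 shows that $(\mathbb R,0)$ is not a cone.

Nor is $([0,\infty),a)$ a cone for any $a>0$. Otherwise its tangent cone $\mathbb R$ at $a$ would be an asymptotic cone of $M$, by a diagonal argument. So the only possible one-dimensional cone is $([0,\infty),0)$. This proves the first assertion of Theorem A.

If $V(R)=o(R^2)$, Theorem C shows that every cone is one-dimensional. Thus every cone is $([0,\infty),0)$, which gives B(1).

**The fundamental group.** Let $\pi:(\tilde M,\tilde p)\to(M,p)$ be the universal cover, with deck group $\Gamma$. Put $\|\gamma\|=d(\tilde p,\gamma\tilde p)$. The following lemma completes the proof of Theorem A. It is a quantitative form of Sormani's argument [S2]; compare [NPZ1, Proposition 3.2].

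**Lemma 4.** *If the base point of every asymptotic cone is a pole, then $\Gamma$ is finitely generated. Moreover, there are constants $C,m_0$ such that every $\gamma\in\Gamma$ has word length at most $C(1+\|\gamma\|)^{m_0}$.*

*Proof.* It suffices to find $\varepsilon,L_0>0$ such that each $\gamma$ with $\|\gamma\|>L_0$ is a product of two elements of norm at most $(1-\varepsilon)\|\gamma\|$. Iteration then gives both conclusions, with the finite generating set $\{\|\gamma\|\le L_0\}$.

Suppose this fails. Then there are $\gamma_i$ with $L_i=\|\gamma_i\|\to\infty$ that are not products of two elements of norm at most $(1-1/i)L_i$. Let $z_i$ be the midpoint of a segment from $\tilde p$ to $\gamma_i\tilde p$. For every $g\in\Gamma$,
$$d(z_i,g\tilde p)\ge(\tfrac12-\tfrac1i)L_i,$$
since otherwise $\gamma_i=g\cdot g^{-1}\gamma_i$ is such a product. After passing to a subsequence,
$$(L_i^{-1}M,p,\pi z_i)\to(X,o,z),\qquad d(o,z)=\tfrac12 .$$

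Fix $s\in(0,1/8)$. Since $o$ is a pole, there is $q\in X$ with $d(z,q)=s$ and $d(o,q)=\frac12+s$. Lifting approximations of $q$ gives $q_i\in\tilde M$ with
$$d(q_i,z_i)\le(s+o(1))L_i,\qquad d(q_i,\Gamma\tilde p)\ge(\tfrac12+s-o(1))L_i .$$
So the excess $d(q_i,\tilde p)+d(q_i,\gamma_i\tilde p)-L_i$ is at least $(2s-o(1))L_i$.

We use the Abresch–Gromoll inequality [AG], applied in $\tilde M\times\mathbb R$. If a point is within distance $h$ of a segment and at distance at least $\ell\ge2h$ from both endpoints, its excess is at most $C(n)h(h/\ell)^{1/n}$. Hence $2s\le C(n)s(2s)^{1/n}$, which is false for small $s$. ∎

## 6. Proof of Theorem B(2)

Assume $V(R)=o(R^2)$, and let $\chi\in H^1(M;\mathbb R)=\operatorname{Hom}(\Gamma,\mathbb R)$.

If $M$ splits off a line, the other factor is compact, by the Calabi–Yau linear lower bound for volume growth. Bochner's theorem for closed manifolds then applies. So assume that $M$ does not split off a line.

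We construct nearly minimal multivalued graphs with periods proportional to $\chi$. The motivation is the classical Jacobi equation for $(1+|du|^2)^{-1/2}$ on a minimal graph.

**Step 1: a representative of polynomial size.** By Section 5, $|\chi(\gamma)|\le C(1+\|\gamma\|)^{m_0}$. For large $R$, let $\psi=\min\{1,(R+2-d_{\tilde p})_+\}$. On $\pi^{-1}(B_{R+1}(p))$ define
$$u(x)=\frac{\sum_\gamma\chi(\gamma)\psi(\gamma^{-1}x)}{\sum_\gamma\psi(\gamma^{-1}x)} .$$
The denominator is at least $1$, and $u(\gamma x)=u(x)+\chi(\gamma)$.

On $B_{R+1}(\tilde p)$, only terms with $\|\gamma\|\le2R+3$ contribute. By packing and Bishop's inequality, there are at most $CR^n$ such terms. Thus $du$ descends to a measurable $1$-form $\alpha$ on $B_R=B_R(p)$ with $|\alpha|\le CR^{2n+m_0}$.

**Step 2: minimization.** Put $\tau=1/\log R$, and assume $\tau\le1/8$. Let $\Phi(\xi)=(1+|\xi|^2)^{(1+\tau)/2}$. For $\lambda\in[0,1]$, the functional
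$$J_\lambda(f)=\int_{B_R}\Phi(\lambda\alpha+df),\qquad f\in W_0^{1,1+\tau}(B_R),$$
is coercive and strictly convex. Let $f_\lambda$ be its unique minimizer, and set
$$\omega_\lambda=\lambda\alpha+df_\lambda,\qquad W_\lambda=(1+|\omega_\lambda|^2)^{1/2}.$$

If $h$ is a local primitive of $\omega_\lambda$, then $h(x)+z$ is $(1+\tau)$-harmonic on an open subset of $M\times\mathbb R$. It has a locally Hölder continuous gradient by [T]. This gradient never vanishes, so the function is smooth by Schauder theory. Hence $\omega_\lambda$ is a smooth closed form on $B_R$ with periods $\lambda\chi$.

Comparison with $f=0$ gives an exponent $m$, independent of $\lambda$ and of large $R$, such that
$$\int_{B_R}W_\lambda\le R^m .\tag{6}$$

Let $\kappa(\lambda)$ be the mean of $W_\lambda^{-2}$ over $B_1(p)$. We claim that $\kappa$ is continuous. If $\lambda_j\to\lambda$, then $(f_{\lambda_j})$ is a minimizing sequence for $J_\lambda$, because $\alpha$ is bounded and $(df_{\lambda_j})$ is bounded in $L^{1+\tau}$. With $\xi_j=\lambda\alpha+df_{\lambda_j}$, the nonnegative functions
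$$\tfrac12\Phi(\xi_j)+\tfrac12\Phi(\omega_\lambda)-\Phi\big(\tfrac12(\xi_j+\omega_\lambda)\big)$$
therefore tend to $0$ in $L^1$. Strict convexity gives $\xi_j\to\omega_\lambda$ in measure, and the claim follows.

Since $\kappa(0)=1$, we can choose $\lambda\in(0,1]$ such that
$$\kappa(\lambda)\ge\tfrac12,\quad\text{with equality unless }\lambda=1.\tag{7}$$
Fix this $\lambda$, and write $\omega$ and $W$ for $\omega_\lambda$ and $W_\lambda$.

**Step 3: a Bochner inequality.** Identify $1$-forms with vector fields. The Euler–Lagrange equation says that $Z=W^{\tau-1}\omega$ is divergence free. Define
$$S=\nabla\omega,\qquad A=I-(1-\tau)\frac{\omega\otimes\omega}{W^2},\qquad U=\frac{W^{2\tau}-1}{2\tau}\ge0 .$$
The endomorphism $S$ is symmetric, and $W^{-2}I\le A\le I$. From $\nabla W=S\omega/W$ we obtain
$$\nabla Z=W^{\tau-1}AS,\qquad\nabla_ZZ=W^{2\tau-2}AS\omega=A\nabla U .$$
Every divergence-free field satisfies $\operatorname{div}(\nabla_ZZ)=\operatorname{tr}((\nabla Z)^2)+\mathrm{Ric}(Z,Z)$. Consequently,
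$$\operatorname{div}(A\nabla U)\ge W^{2\tau-2}\,|A^{1/2}SA^{1/2}|^2\ge W^{-6}|\nabla\omega|^2 .\tag{8}$$

**Step 4: two logarithmic cutoffs.** If $W\le R^{2m}$, then $W^{4\tau}\le e^{8m}$. Otherwise $W^{4\tau}\le W^{1/2}\le R^{-m}W$. Thus
$$U^2\le(\log R)^2\big(e^{8m}+R^{-m}W\big).\tag{9}$$

For $j=1,2$, let $\phi_j$ equal $1$ on $B_{R^{j/4}}$, vanish outside $B_{R^{(j+1)/4}}$, and be affine in $\log d_p$ in between. Then $|\nabla\phi_j|\le4/(d_p\log R)$. Put
$$v_R=\sup_{s\ge R^{1/4}}V(s)/s^2,$$
which tends to $0$ as $R\to\infty$. Summing over dyadic annuli, and then using (6) and (9), gives
$$\int|\nabla\phi_j|^2\le\frac{Cv_R}{\log R},\qquad\int U^2|\nabla\phi_2|^2\le C(v_R\log R+1).$$

Test $\operatorname{div}(A\nabla U)\ge0$ against $\phi_2^2U$. By Cauchy–Schwarz and $A\le I$,
$$\int\phi_2^2\langle A\nabla U,\nabla U\rangle\le4\int U^2|\nabla\phi_2|^2\le C(v_R\log R+1).$$
Now test (8) against $\phi_1$. Since $\phi_2=1$ on $\operatorname{supp}\phi_1$,
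$$\begin{aligned}\int_{B_{R^{1/4}}}W^{-6}|\nabla\omega|^2&\le-\int\langle A\nabla U,\nabla\phi_1\rangle\\&\le C(v_R\log R+1)^{1/2}\Big(\frac{v_R}{\log R}\Big)^{1/2}\longrightarrow0 .\end{aligned}\tag{10}$$

**Step 5: passing to the limit.** Take $R_j\to\infty$, with corresponding $\lambda_j$, $\omega_j$ and $W_j$. Put
$$a_j=W_j^{-2},\qquad Y_j=W_j^{-3}\omega_j .$$
Both are bounded by $1$, and their covariant derivatives are bounded by $4W_j^{-3}|\nabla\omega_j|$.

By (10) and Rellich's theorem, we may pass to a subsequence with $\lambda_j\to\lambda_\infty$, along which $a_j\to a$ and $Y_j\to Y$ strongly in $W^{1,2}_{\rm loc}$. Here $a$ is constant and $Y$ is parallel. By (7), $a\ge\frac12$. Since $\omega_j=a_j^{-3/2}Y_j$, the forms $\omega_j$ converge locally in measure to the parallel form $\omega_\infty=a^{-3/2}Y$, and
$$1+|\omega_\infty|^2=1/a.$$

We check that the periods pass to the limit. Represent any free homotopy class by an immersed loop, and traverse it twice so that its normal bundle is trivial. The normal exponential map gives a local diffeomorphism $S^1\times D^{n-1}\to M$. By Fubini's theorem, along a further subsequence, $a_j$ and $Y_j$ converge in $W^{1,2}$, hence uniformly, on almost every loop $S^1\times\{z\}$. As $a>0$, the forms $\omega_j$ converge uniformly on such a loop. Therefore $[\omega_\infty]=\lambda_\infty\chi$.

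If $\lambda_\infty=0$, then $a=\frac12$ by (7). In that case $\omega_\infty$ is an exact parallel form of length one, so $M$ splits off a line, contrary to assumption. Thus $\lambda_\infty>0$, and $\omega_\infty/\lambda_\infty$ is a parallel representative of $\chi$. ∎

## 7. Proofs of Theorem B(3) and B(4)

By Theorem A, $\pi_1(M)$ is finitely generated. It has polynomial growth [Mi], so it is virtually nilpotent [Gro]. Finite covers also have volume growth $o(R^2)$. We may therefore assume that $\Gamma=\pi_1(M)$ is torsion-free and nilpotent.

Let $\Gamma\to\mathbb Z^b$ be the abelianization modulo torsion, with kernel $\Gamma_1$. By B(2), its components are represented by linearly independent parallel forms. These forms become exact on $\hat M=\tilde M/\Gamma_1$, and their primitives give an isometric splitting
$$\hat M=\mathbb R^b\times N,\qquad\pi_1(N)=\Gamma_1,$$
for some inner product on $\mathbb R^b$. The deck group $\mathbb Z^b$ acts by integer translations on $\mathbb R^b$ and by isometries on $N$.

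The set $(0,1)^b\times N$ injects into $M$, so $N$ has volume growth $o(R^2)$. Hence every class in $H^1(N;\mathbb R)$ has a parallel representative. This is Bochner's theorem if $N$ is compact, it is trivial if $N=\mathbb R$, and otherwise it is B(2).

Suppose $\Gamma_1\ne1$. Then $\Gamma_1$ is infinite, finitely generated and nilpotent, so
$$H^1(N;\mathbb R)=\operatorname{Hom}(\Gamma_1,\mathbb R)\ne0.$$
The action of $\mathbb Z^b$ on this space is induced by conjugation in $\Gamma$. It is unipotent because $\Gamma$ is nilpotent. So it fixes some class $\chi\ne0$.

The group $\mathbb Z^b$ acts orthogonally on the finite-dimensional space of parallel $1$-forms on $N$. The shortest parallel representative of $\chi$ is unique, and is therefore invariant. Its pullback to $\hat M$ descends to a closed form on $M$ with a nonzero period on $\Gamma_1$. But every homomorphism $\Gamma\to\mathbb R$ vanishes on $\Gamma_1$, a contradiction.

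Thus $\Gamma=\mathbb Z^b$ and $\tilde M=\mathbb R^b\times N$. Since $M$ is noncompact, $b\le n-1$. This proves B(3). If $\mathrm{Ric}>0$ at some point, the splitting forces $b=0$, which proves B(4). ∎
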